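\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\tors}{\operatorname{tors}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{A Polynomial Form of Merel's Theorem, Nearly Linear over the Field of Moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

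\begin{abstract}
Let $E$ be an elliptic curve over a number field $K$ of degree $d$, and let $d_0$ be the degree of its $j$-invariant. We prove that $|E(K)_{\tors}| \ll_\eps d_0^{A}d^{1+\eps}$ for an absolute constant $A$. This makes Merel's bound polynomial in $d$, and gives the optimal exponent whenever $d_0=d^{o(1)}$. The proof converts the vanishing of central $L$-values into an identity between N\'eron--Tate heights on a modular curve. Positivity in a theta relation shows that one term of this identity dominates all the others.
\end{abstract}

\maketitle

\section{Introduction}
Let $E$ be an elliptic curve over a number field $K$ of degree $d$. Merel \cite{Mer96}, following Mazur \cite{Maz77} and Kamienny \cite{Kam92}, proved that $|E(K)_{\tors}|$ is bounded in terms of $d$. Put $d_0=[\Q(j(E)):\Q]$, so that $d_0\le d$. We prove the following strengthening.

\begin{theorem}\label{Main}
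There is an absolute constant $A$, and for each $\eps>0$ an effective constant $C(\eps)$, such that
$$|E(K)_{\tors}|\le C(\eps)\,d_0^{A}\,d^{1+\eps}.$$
\end{theorem}

In particular the torsion of every elliptic curve is bounded by a fixed polynomial in $d$. The factor $d^{1+\eps}$ cannot be replaced by $d$, even for $d_0=1$, because the torsion of a CM curve has order $\gg d\log\log d$ along a sequence of fields \cite{Bre10}. The proof gives $A=2250$, which we have not tried to optimize.

The known explicit forms of Merel's theorem are exponential. Oesterl\'e bounded the torsion primes by $(1+3^{d/2})^2$, see \cite[Appendix A]{DKSS}, and Parent \cite{Par99} treated prime powers. Yap's recent proof \cite{Yap26} builds the required rank zero quotient of $J_0(p)$ from CM points, and ends with the same formal immersion argument. That argument needs every conjugate of the given point to reduce to a cusp at a small prime, which is where the exponential comes from.

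Better bounds are known for special curves. Hindry and Silverman \cite{HS99} obtained $O(d\log d)$ for integral $j$, and Clark and Pollack \cite{CP15} obtained $O(d\log\log d)$ for CM curves. The closest predecessor of Theorem \ref{Main} is \cite{CP18}, which gives $O(d^{5/2+\eps})$ for $d_0=1$, and for fixed $d_0$ under a uniformity hypothesis on isogenies. See also \cite{BG24,Bou26} for work around curves with rational $j$-invariant, and \cite{BD23} for torsion over unramified extensions.

We keep rank zero quotients as the arithmetic input, in the form of Kato's theorem, but use heights in place of formal immersions.

\subsection{A simple case}
The main estimate is easiest to see on $X_0(p)$. Let $x,y$ be points whose $j$-invariants have height about $H$. A uniform version of Mumford's gap principle says that their N\'eron--Tate pairing satisfies $\langle x,y\rangle\le O((H+\log p)/p)$ if $x\neq y$, whereas $\langle x,x\rangle$ has size $H$. We need a bound for $\langle x,y\rangle$ from below too.

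A weight two form fixed by the involution $w_p$ vanishes at $i/\sqrt p$. Hence
$$\sum_{n\ge1}e^{-2\pi n/\sqrt p}\,\langle T_nx+w_pT_nx,\,y\rangle=0.$$
All the coefficients are positive, and their total weight is $O(p)$. If the curves underlying $x$ and $y$ are not isogenous, the positive terms add up to $O(H+\log p)$, and so the negative terms do as well. The point $x$ occurs in $T_{k^2}x$ for every $k\le p^{1/4}$. Therefore $|\langle x,y\rangle|\ll p^{-1/4}(H+\log p)$.

On the other hand, a rational divisor class $D$ involves only newforms with $L(f,1)=0$, so a smoothed form of $\sum T_n/n$ nearly kills it. Take for $D$ the sum of the conjugates of $x$, and pair with $x$. The estimate just described shows that there is not enough left to cancel $\langle x,x\rangle$, unless $H$ is small.

\subsection{The general case}
Carrying this out at arbitrary level gives the following bound for Galois stable subgroups.

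\begin{theorem}\label{Stable}
Let $E$ be an elliptic curve without CM over a number field $F$ of degree $e$. Let $V\subset E(\Qb)$ be a finite subgroup stable under $\Gal(\Qb/F)$, and let $\cO\subset\End(V)$ be the ring generated by the Galois action. If $B\ge1$ and $|\cO|\le B|V|$, then
$$|V|^{1-\eps}\ll_\eps e^{90}B^{6}\,[F(V):F].$$
\end{theorem}

The field $F(V)$ may have degree nearly $|V|$, which gives far too many conjugates to treat one at a time. The hypothesis on $\cO$ lets us collect them into $e$ groups, each contained in a lattice of large index, and estimate each group at once. Section \ref{sec:heights} contains the estimates for heights, and Section \ref{sec:theta} the positive relations. Section \ref{sec:isog} treats conjugates of $E$ that are isogenous to $E$. Theorem \ref{Stable} is proved in Section \ref{sec:stable}. Theorem \ref{Main} follows from it by group theory in Section \ref{sec:groups}.

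\subsection{Further remarks}
One expects a bound $O(d\log\log d)$ with no factor depending on $d_0$. We do not prove this, nor the bound $O(d^{1+\eps})$ for all curves. The difficulty is to show that the sum of the conjugates of $x$ has large height when $j(E)$ itself has many conjugates.

The gap principle is Mumford's \cite{Mum65}. Bounding heights by means of a quotient of small rank goes back to Demjanenko and Manin, and Parent \cite{Par18} did this quantitatively for quadratic points on $X_0(p)$. The modularity of generating series of heights is central to \cite{GZ86,YZZ13}. Our archimedean estimates follow the heat kernel method of Jorgenson and Kramer \cite{JK06}, and Section \ref{sec:groups} begins with a Harder--Narasimhan argument.

\subsection{AI Disclosure}
The proofs and the text of this paper were produced by an AI model.

\section{Estimating heights on modular curves}\label{sec:heights}
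Fix $\Qb\subset\C$. A sum $\sum_v$ runs over the places of a sufficiently large number field $L$, with weights $[L_v:\Q_v]/[L:\Q]$. The letters $c,C$ denote positive absolute constants which may change from line to line. Put $H(E)=1+h(j(E))$, and let $h_F$ be the stable Faltings height. We use the standard facts $H(E)\asymp\max(1,h_F(E))$ and $H(E/A)\ll H(E)+\log|A|$.

Let $60\mid N$, and let $X$ be the connected modular curve over $\Qb$ attached to a group $\Gamma$ with $\pm\Gamma(N)\subset\Gamma\subset\SL_2(\Z)$. Let $n$ be the degree of $j\colon X\to\mathbb P^1$. Points of $X$ are non-cuspidal unless we say otherwise. We map $x$ to the class of $x-(\text{cusp})$ in $\operatorname{Jac}(X)(\Qb)\otimes\R$. By the Manin--Drinfeld theorem this class is independent of the cusp and compatible with Hecke correspondences. Write $\langle x,y\rangle$ for the N\'eron--Tate pairing. Put $\tau_v=\log N$ if $v\mid N\infty$ and $\tau_v=0$ otherwise, so that $\sum_v\tau_v\ll\log^2N$.

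We now choose Green functions $G_v$. For finite $v$, let $\mu_v$ be the pullback of the Gauss point of the $j$-line to the Berkovich curve of $X$, scaled to mass one. Let $G_v(\cdot,y)$ be the function of $\mu_v$-mean zero with Laplacian $\delta_y-\mu_v$, normalized to have singularity $-\log|t|$ at $y$; see \cite{Thu05}. At an infinite place $X$ is again a congruence quotient of the upper half-plane, and we put
$$G_v(z,z')=2\pi\int_0^\infty\Big(K_t(z,z')-\frac3{\pi n}\Big)dt,\qquad K_t(z,z')=\sum_{\gamma\in\Gamma/\pm1}k_t(\rho(\gamma z,z')).$$
Here $\rho$ is the hyperbolic distance and $k_t$ is the heat kernel. At every place, $G_v$ computes N\'eron's local symbol on divisors of degree zero. These functions are also \emph{additive}: for a covering $\pi\colon X'\to X$ of such curves,
$$\sum_{y'\in\pi^*y}G_v(x',y')=G_v(\pi x',y).$$

We may represent the classes of $x$ and $y$ by $x-\frac1nj^*(b)$ and $y-\frac1nj^*(b')$, with suitable $b,b'\in\{2,3,4,5\}$. Additivity reduces the terms involving $b,b'$ to the $j$-line, and we get
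\begin{equation}\label{eq:local}
\langle x,y\rangle=-\sum_vG_v(x,y)+O\Big(\frac{H(x)+H(y)}n\Big)\qquad(x\ne y).
\end{equation}

Let $c_v(x)$ be the depth of $x$ in the cusps, defined as follows. If $v$ is finite and $|j(x)|_v>1$, then $x$ lies in the Tate disc of a cusp of some width $w$, with parameter $t=q^{1/w}$, and $c_v(x)=-\log|t(x)|_v$. At the other finite places $c_v(x)=0$. At an infinite place, $c_v(x)$ is the maximum of $1$ and of the heights $\im(z)/w$ of $x$ at the cusps. Clearly $\sum_vc_v(x)\ll H(x)$.

\begin{proposition}\label{Arch}
Let $v$ be infinite, and let $z,z'$ represent distinct points $x,y$. Then
\begin{align*}
G_v(x,y)&\ge c\sum_{\gamma}\log^+\frac1{\rho(\gamma z,z')}-\frac Cn\log\big(Nc_v(x)c_v(y)\big),\\
G_v(x,y)&\le C\Big(\log^+\frac1{\rho(x,y)}+c_v(x)+c_v(y)\Big).
\end{align*}
\end{proposition}

\begin{proof}
The elements of $\operatorname{PSL}_2(\Z)$ that move $z$ by less than a small absolute constant lie in one elliptic or parabolic cyclic group. So the number of $\gamma$ with $\rho(\gamma z,z')\le r$ is $O(1+rc_v(x))$ for $r\le1$, and $O(e^rc_v(x))$ for $r\ge1$. In particular $K_1(z,z)\ll c_v(x)$. Selberg's bound $3/16$ for the spectral gap gives
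\begin{equation}\label{eq:gap}
\Big|K_t(z,z')-\frac{3}{\pi n}\Big|\ll e^{-3t/16}\sqrt{c_v(x)c_v(y)}\qquad(t\ge1).
\end{equation}
We also have $\log^+(1/\rho)\ll\int_0^1k_t(\rho)\,dt\ll\log^+(1/\rho)+e^{-2\rho}$. The upper bound follows. For the lower bound, use $K_t\ge0$ when $1\le t\le C\log(Nc_v(x)c_v(y))$, and \eqref{eq:gap} for larger $t$.
\end{proof}

\begin{proposition}\label{Finite}
For finite $v$ we have $G_v(\cdot,y)\ge-C\tau_v/n$ on the whole Berkovich curve.
\end{proposition}

\begin{proof}
By additivity we may take $X=X(N)$. The minimum is attained on the support of $\mu_v$. If $v\nmid N$ this is one point, and the minimum is zero.

Let $v\mid p$, and write $N=p^kN'$ with $k\ge1$ and $p\nmid N'$. By \cite[Chapters 10 and 13]{KM85}, $X(N)$ has a regular model over $\Z_p^{\rm ur}[\zeta_N]$ that is finite over the $j$-line. Its special fibre is reduced, with $r=p^k+p^{k-1}$ components $C_a$, each of which passes through every supersingular point. Thus $C_a\cdot C_b\ge s:=|\SL_2(\Z/N')|/24$ for $a\ne b$. The measure $\mu_v$ is uniform on the corresponding $r$ points.

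Let $\phi_a\log p/\varphi(p^k)$ be the values of $G_v(\cdot,y)$ at these points, so that $\sum\phi_a=0$. They do not change if we replace $y$ by the average $Y$ of its conjugates over the base. They are determined by $(Y+\sum_b\phi_bC_b)\cdot C_a=1/r$. If $\phi_a$ is the smallest, then
$$-sr\phi_a\le\sum_{b\ne a}(C_a\cdot C_b)(\phi_b-\phi_a)\le1/r.$$
This is enough, since $sr^2\varphi(p^k)\gg n$.
\end{proof}

Write $G_v^+=\max(G_v,0)$. The two propositions and \eqref{eq:local} give the gap principle
\begin{equation}\label{eq:Mumford}
\langle x,y\rangle=-\sum_vG_v^+(x,y)+O\Big(\frac{H(x)+H(y)+\log^2N}n\Big)\qquad(x\ne y).
\end{equation}

For the rest of this section assume $\Gamma\subset\Gamma(2)$, so that the Legendre function $\lambda\colon X\to\mathbb P^1$ is unramified outside the cusps. For finite $v$ we attach to $x$ an open disc $\mathbb D\ni x$. If $|j(x)|_v>1$, it is the Tate disc. Otherwise $\log|\lambda(x)|_v$ and $\log|1-\lambda(x)|_v$ are $O(\tau_v)$, and $X(N)$ splits completely over the open disc $\mathbb B$ of radius $e^{-C\tau_v}$ about $\lambda(x)$. For $v\nmid N$ this is good reduction. For $v\mid p\mid N$ it is the theorem of Dwork and Robba \cite{DR79} that a finite \'etale cover of degree $k$ of an open disc splits once the radius is divided by $kp^{1/(p-1)}$. In this case $\mathbb D$ is the sheet of $X$ over $\mathbb B$ that contains $x$.

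Identify $\mathbb D$ with the open unit disc by a parameter $t$. Then
\begin{equation}\label{eq:disc}
G_v(x,y)=O(\tau_v)+\begin{cases}-\log|t(x)-t(y)|_v&\text{if }y\in\mathbb D,\\0&\text{otherwise.}\end{cases}
\end{equation}
Indeed, the error is exactly $G_v(\zeta,y)$, where $\zeta$ is the boundary point of $\mathbb D$. Proposition \ref{Finite} bounds it below. By the same proposition and additivity, it is at most $G_v(j(\zeta),j(y))+C\tau_v$. This is $O(\tau_v)$ because $j(\zeta)$ has diameter at least $e^{-C\tau_v}$.

\begin{proposition}\label{Self}
If $x$ has underlying elliptic curve $E$, then
$$\langle x,x\rangle=2h_F(E)+O\Big(\sum_vc_v(x)+\log^2N+\frac{H(E)}n\Big).$$
In particular $\langle x,x\rangle\ll H(E)+\log^2N$.
\end{proposition}

\begin{proof}
Let $\omega=d\lambda/(\lambda(1-\lambda))^{2/3}$. Its cube is rational, and $\omega$ equals $\eta^4\,dq/q$ up to a constant that is a unit away from $2$. The formula \eqref{eq:local} remains true for $x=y$ if we set
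$$G_v(x,x)=\lim_{y\to x}\big(G_v(x,y)+\log|\lambda(y)-\lambda(x)|_v\big)+\log\Big|\frac{\omega}{d\lambda}(x)\Big|_v;$$
see \cite[II.8]{GZ86}. For finite $v$, \eqref{eq:disc} gives
$$G_v(x,x)=\log|\omega/dt|_v+O(\tau_v)=-\tfrac16\log^+|j(x)|_v+c_v(x)+O(\tau_v).$$
For infinite $v$, separate the term $\gamma=1$ in the proof of Proposition \ref{Arch}. Since $\Gamma$ has no elliptic elements, this gives $G_v(x,x)=\log(\im(z)|\eta(z)|^4)+O(c_v(x))$. The main terms add up to $-2h_F(E)+O(1)$.
\end{proof}

\section{Constructing positive relations}\label{sec:theta}
In this section and the next, $E/\Qb$ is an elliptic curve without CM, $V$ is a subgroup of order $T$, and $N=60T$. We write $a\preceq b$ if $a\le C(\eps)N^\eps b$ for every $\eps>0$.

Let $E'/\Qb$ be any elliptic curve, and put $H=H(E)+H(E')$. A \emph{virtual isogeny} of degree $k$ from $E$ to $E'$ is a pair $\gamma=(A,g)$, where $A\subset E$ is a subgroup of order $k$ and $g\colon(E/A)[N]\to E'[N]$ is a symplectic isomorphism. We call it \emph{genuine} if $g$ comes from an isomorphism of curves. So the genuine ones are just the isogenies. Every $\gamma$ induces an element of $\Hom(E[N],E'[N])$, and we write $\gamma\in\Lambda$ if this element lies in a given subset $\Lambda$.

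A symplectic basis of $E'[N]$ and its pullback by $g$ define two points of $X(N)$. Their pairing is independent of the basis, and we denote it by $\langle\gamma\rangle$. By \eqref{eq:Mumford} and Proposition \ref{Self} we have the one-sided bounds
\begin{equation}\label{eq:onesided}
\langle\gamma\rangle\preceq\begin{cases}H&\text{if $\gamma$ is genuine},\\HN^{-3}\log(2\deg\gamma)&\text{otherwise.}\end{cases}
\end{equation}
Our goal is to bound
$$W(\Lambda,Y)=\sum_{\gamma\in\Lambda,\ \deg\gamma\le Y}\nu(\gamma),\qquad\text{where }\nu(\gamma)=|\langle\gamma\rangle|+HN^{-3}.$$

Choose points $z,z'$ of the upper half-plane representing $E,E'$. Then virtual isogenies correspond to cosets $\Gamma(N)\gamma$ of integer matrices of positive determinant, with $\deg\gamma=\det\gamma$ and $\langle\gamma\rangle=\langle\gamma z,z'\rangle$. We may identify $\Hom(E[N],E'[N])$ with $M_2(\Z/N)$ so that $\gamma$ induces its own reduction. Let $(\gamma,\delta)=\det(\gamma+\delta)-\det\gamma-\det\delta$. For a function $\psi$ on $M_2(\Z/N)$ put
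$$\hat\psi(\delta)=N^{-2}\sum_\gamma\psi(\gamma)e^{2\pi i(\gamma,\delta)/N}.$$

\begin{proposition}\label{Theta}
If $\psi$ is real and even, and $Y>0$, then
$$\sum_\gamma\psi(\gamma)e^{-2\pi\deg\gamma/Y}\langle\gamma\rangle+\frac{Y^2}{N^2}\sum_\gamma\hat\psi(\gamma)e^{-2\pi Y\deg\gamma/N^2}\langle\gamma\rangle=0.$$
\end{proposition}

\begin{proof}
This is the transformation law of Shimizu's theta kernel, compare \cite{YZZ13}, and we recall the computation. For a weight two cusp form $f$ on $\Gamma(N)$ put
$$Z_\psi(t)f=\sum_{\Gamma(N)\gamma}\psi(\gamma)e^{-2\pi t\det\gamma/N}f|\gamma.$$
The algebra $\End(\operatorname{Jac}X(N))\otimes\R$ acts faithfully on cusp forms. So it suffices to prove $Z_\psi(t)=-t^{-2}Z_{\hat\psi}(1/t)$ and to take $t=N/Y$.

For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ and variables $z,z'$, let
$$P=\frac{az+b-\bar z'(cz+d)}{2\sqrt{\im z\,\im z'}},\qquad Q=\frac{az+b-z'(cz+d)}{2\sqrt{\im z\,\im z'}},$$
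so that $\det\gamma=|P|^2-|Q|^2$. Put
$$\Theta_\psi(t)=\sum_{\gamma\in M_2(\Z)}\psi(\gamma)\bar P^2e^{-2\pi t(|P|^2+|Q|^2)/N}.$$
The polynomial $\bar P^2$ is harmonic of degree two, so Poisson summation gives $\Theta_\psi(t)=-t^{-4}\Theta_{\hat\psi}(1/t)$. Integrate $\im(z')f(z')\Theta_\psi(t)$ over $z'\in X(N)$ and unfold. Singular matrices contribute nothing because $f$ is cuspidal. For the others use polar coordinates about the minimum of $|P|^2+|Q|^2$. The angular integral vanishes if $\det\gamma<0$, and picks out the value of $f$ at $\gamma z$ if $\det\gamma>0$. The result is $t^{-1}\im(z)(Z_\psi(t)f)(z)$, times a nonzero constant independent of $t$ and $\psi$.
\end{proof}

\begin{proposition}\label{Count}
A subgroup $\Lambda$ of index $I$ contains $\preceq N^3Y^2/I$ virtual isogenies of degree at most $Y$.
\end{proposition}

\begin{proof}
Let $\Z_N=\prod_{p\mid N}\Z_p$. Write the degree as $ab$, with $a\mid N^\infty$ and $(b,N)=1$. There are at most $\sigma(a)\sigma(b)N^3$ virtual isogenies of this degree. Since $\Lambda$ is stable under scalars, the proportion of them in $\Lambda$ is the probability that $\gamma\in M_2(\Z_N)$ lies in $\Lambda$, given that $\det\gamma\in ab(\Z_N^\times)^2$. The latter event has Haar measure at least $c^{\omega(N)}\sigma(a)/a^2$, where $\omega(N)$ is the number of primes dividing $N$. Hence the count in degree $ab$ is
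$$\preceq N^3a^2\sigma(b)\operatorname{meas}\{\gamma\in\Lambda:\det\gamma\in a\Z_N^\times\}.$$
Now use $\sum_{b\le Y/a}\sigma(b)\le(Y/a)^2$, and sum over $a$.
\end{proof}

Let $\fA\subset\Hom(E[N],E'[N])$ be the subgroup of maps that kill $V$. It has index $T^2$. Write $V\simeq\Z/N_1\times\Z/N_2$ with $N_2\mid N_1$. In a suitable basis, $\fA$ consists of the matrices with columns divisible by $N_1$ and $N_2$, and $\fA^\perp$ of those with columns divisible by $N/N_2$ and $N/N_1$. So degrees in $\fA$ are divisible by $T$, and degrees in $\fA^\perp$ are divisible by $N^2/T$.

\begin{proposition}\label{Sums}
Let $B\ge1$, and let $\Lambda\supset\fA$ be a subgroup of index $I\ge T/B$. Let $m\le\infty$ be the least degree of a genuine isogeny in $\Lambda$.
\begin{enumerate}[\rm(a)]
\item For $1\le Y\le T$ we have $W(\Lambda,Y)\preceq H\big(1+\sqrt{Y/m}+BY^{3/2}T^{-1/2}\big)$.
\item We have $W(\Lambda,1)\preceq H\big(m^{-1/2}+BT^{-1/6}\big)$.
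\item If $\gamma_0$ is injective on $V$ and $Y\le N^{10}$, then $W(\gamma_0+\fA,Y)\preceq H(1+Y^2/T^2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Take $\psi=1_\Lambda$ in Proposition \ref{Theta}, so that $\hat\psi=(N^2/I)1_{\Lambda^\perp}$. All the coefficients are nonnegative. Since the sum is zero, the sum of the absolute values of its terms is twice the sum of its positive terms, to which \eqref{eq:onesided} applies.

Apply Proposition \ref{Count} to $\Lambda$ and to $\Lambda^\perp$, which has index $N^4/I$. The non-genuine terms, and the summands $HN^{-3}$ in $\nu$, contribute $\preceq H(Y^2/I+1)$. Next, $\Hom(E,E')$ has rank at most one. So the genuine terms have total weight $O(\sqrt{Y/m})$ in the first sum. They have total weight $O(I^{-1}Y^2\sqrt{T/Y})$ in the second, because $\Lambda^\perp\subset\fA^\perp$. This proves (a).

(b) Composition with $[k]$ preserves $\Lambda$ and $\nu$, and multiplies degrees by $k^2$. Hence $\lfloor T^{1/6}\rfloor W(\Lambda,1)\le W(\Lambda,T^{1/3})$, and we apply (a).

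(c) We may assume $Y\ge T$. Take $\psi=2\cdot1_\fA+1_{\gamma_0+\fA}+1_{-\gamma_0+\fA}$, so that $0\le\hat\psi\le4N^2T^{-2}1_{\fA^\perp}$. As in (a), the terms from $\fA$ and $\fA^\perp$ contribute $\preceq HY^2/T^2$. The genuine terms in $\pm\gamma_0+\fA$ have weight $O(1+\sqrt{Y/T})$. Finally, if $(A,g)\in\gamma_0+\fA$, then $|A|$ is determined modulo $N_2$. For each $A$, the map $g$ is determined on a subgroup isomorphic to $V$, which leaves $O(N^3/(N_1^2N_2))$ choices. So for $Y'\ge T$ the coset contains $O(N^3Y'^2T^{-2}\log 2Y')$ virtual isogenies of degree at most $Y'$, and these also contribute $\preceq HY^2/T^2$.
\end{proof}

\section{The case of isogenous curves}\label{sec:isog}
Proposition \ref{Sums}(b) says nothing when $m$ is small. In that case we show that two points can be $v$-adically close only near a cusp or near one of a few CM points.

Let $\cR\subset\End(E[N])$ be a subring of index $I\ge T/B$ that contains $\fA$ and acts on $E[2]$ by scalars. Put
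$$\cE=1+BT^{-1/6}H(E).$$

\begin{proposition}\label{DegreeOne}
Suppose $H(E')=H(E)$, let $g_0\colon E[N]\to E'[N]$ be symplectic, and let $1\le Z\le T$. The sum of $\nu(\gamma)$ over the non-genuine $\gamma\in g_0\cR$ of degree one is
$$\preceq Z^{-1/2}H(E)+Z^7\cE.$$
\end{proposition}

We regard $\cR$ as an order in $M_2(\Z)$. Let $\Gamma=\cR\cap\SL_2(\Z)\subset\Gamma(2)$, let $X$ be its modular curve, and let $x\in X$ be the point given by $E$. The degree $n$ of $X$ satisfies $I\preceq n\preceq I$. The first inequality is Proposition \ref{Count} with $Y=1$. The second holds because units have density at least $c^{\omega(N)}$ in $\cR$ modulo $N$.

For an elliptic curve $E'$ and a symplectic $g_0$, the pair $(E',g_0)$ defines a point $y\in X$, and
\begin{equation}\label{eq:push}
2\langle x,y\rangle=\sum_{\gamma\in g_0\cR,\ \deg\gamma=1}\langle\gamma\rangle .
\end{equation}
If $s\in X$ is a CM point, then $E$ is not isogenous to its underlying curve. So \eqref{eq:Mumford} and Proposition \ref{Sums}(b) give
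\begin{equation}\label{eq:CM}
\sum_vG_v^+(x,s)\preceq H(s)\,\cE.
\end{equation}

\begin{proposition}\label{Cusps}
We have $\sum_vc_v(x)\preceq\cE$.
\end{proposition}

\begin{proof}
Let $1+U\in\Gamma$ generate the unipotent stabilizer of a cusp. For integers $k\ge1$ and $b$, the matrix $k+bU$ lies in $\cR$, has determinant $k^2$, and multiplies the local parameter by $e^{2\pi ib/k}$. Take $0<b<k\le T^{1/6}$ coprime. We may assume that $T$ is large, and we may ignore the places where $c_v(x)\le C\tau_v$.

At each remaining place we obtain $\gg T^{1/3}$ distinct points $y\ne x$ at the same depth as $x$ in the same cusp. Each satisfies $c_v(x)\ll G_v^+(x,y)$, by \eqref{eq:disc} or Proposition \ref{Arch}. All these points are among the $\gamma x$ with $\gamma\in\cR$ and $\det\gamma\le T^{1/3}$, a set that does not depend on $v$. By additivity, \eqref{eq:Mumford} on $X(N)$, and Proposition \ref{Sums}(a) with $E'=E$,
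\[\sum_vc_v(x)\preceq1+T^{-1/3}W(\cR,T^{1/3})\preceq\cE.\qedhere\]
\end{proof}

\begin{proposition}\label{Fixed}
The fixed points of the elliptic matrices in $\cR$ of determinant $m$ give $\preceq m^4$ points $s$ of $X$. Each is a CM point with $H(s)\ll\sqrt m$.
\end{proposition}

\begin{proof}
The height bound holds because $j(s)$ is an algebraic integer whose conjugates are $O(e^{2\pi\sqrt m})$. There are $O(m^{3/2})$ classes of elliptic integer matrices $\alpha$ of determinant $m$ under $\SL_2(\Z)$-conjugacy. Each class gives at most $n\theta$ points, where $\theta$ is the proportion of the $\SL_2(\Z/N)$-conjugates of $\alpha$ that lie in $\cR$.

Write $\alpha=b+k\alpha_0$, with $\alpha_0$ non-scalar modulo every prime. Then $k\le2\sqrt m$. The centralizer of $\alpha_0$ modulo any integer consists of the polynomials in $\alpha_0$, and their determinants include all squares. So the centralizer of $\alpha$ in $\SL_2(\Z/N)$ has order $\preceq k^3N$.

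Let $S$ be the set of elements of $\cR$ modulo $N$ with the same trace and determinant as $\alpha$. Consider the map $(\beta,u,b)\mapsto u\beta+b$ from $S\times(\Z/N)^\times\times\Z/N$ to $\cR$. Its fibres have $\preceq m$ elements, since the discriminant of the image leaves $\preceq m$ choices for $u$, and the trace then leaves at most two for $b$. Hence $|S|\preceq mN^2/I$. So $\theta\preceq m^{5/2}/I$, and the proposition follows from $n\preceq I$.
\end{proof}

\begin{proposition}\label{Close}
Let $z$ represent $x$, let $\gamma\in\cR$ have determinant $m$ with $1\le m\le T$, and suppose that $\gamma z$ represents a point $y\neq x$. Then $\sum_vG_v^+(x,y)\preceq m^7\cE$.
\end{proposition}

\begin{proof}
We use Section \ref{sec:heights} with $Nm$ in place of $N$. Let $X'$ be the curve attached to $\Gamma\cap\gamma^{-1}\Gamma\gamma$, with the maps $\pi_1,\pi_2\colon X'\to X$ induced by $1$ and $\gamma$. Let $S\subset X$ be the image of the set of non-cuspidal points where $\pi_1=\pi_2$. Proposition \ref{Fixed} applies to $S$. We claim that at every place
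\begin{equation}\label{eq:close}
G_v^+(x,y)\ll m^2\sum_{s\in S}G_v^+(x,s)+c_v(x)+c_v(y)+m^2\tau_v.
\end{equation}
The proposition follows by summing over $v$, using \eqref{eq:CM} and applying Proposition \ref{Cusps} to $x$ and to $y$.

\emph{Infinite places.} At $v$ the correspondence is given in the same way by a conjugate order and matrix, for which we keep the same notation. Choose $\gamma$ in its coset so that $\rho=\rho(x,y)$ equals $\rho(z,\gamma z)$. If $\gamma$ is hyperbolic, then $\sinh^2(\rho/2)\ge1/(4m)$. If $\gamma=\pm(\sqrt m+U)$ is parabolic, then $1+U\in\Gamma$, and so $\sinh(\rho/2)\ge1/(2\sqrt m\,c_v(x))$. If $\gamma$ is elliptic, its fixed point gives some $s\in S$, and $\sinh(\rho/2)\ge\sinh\rho(x,s)/(2\sqrt m)$. In each case \eqref{eq:close} follows from Proposition \ref{Arch}.

\emph{Finite places.} By \eqref{eq:disc} we may assume $y\in\mathbb D$. Suppose first that $\mathbb D$ is a Tate disc. Then $q(y)^{b}=q(x)^a$ for positive integers $a,b$ with $ab\mid m$. So either $|t(y)|\ne|t(x)|$, or $t(y)/t(x)$ is a nontrivial $Nm$-th root of unity. In both cases $G_v(x,y)\le c_v(x)+C\tau_v$.

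Now suppose $|j(x)|_v\le1$. Identify $\mathbb B$ with the sheet of $X'$ through the point over $(x,y)$, and centre $t$ at that point. The function $f=\lambda\circ\pi_2-\lambda\circ\pi_1$ on $\mathbb B$ is bounded by $e^{C\tau_v}$. By \eqref{eq:disc}, it satisfies $-\log|f(0)|=G_v(x,y)+O(\tau_v)$. The bound on $f$ also shows that $\pi_2$ maps a subdisc $\mathbb B'=\{|t|<e^{-C\tau_v}\}$ into the sheet $\mathbb D$. Thus every zero of $f$ in $\mathbb B'$ gives a point of $S$.

Let $m'$ be the determinant of the primitive matrix proportional to $\gamma$. If $m'>1$, let $\Phi(J)=\Phi_{m'}(J,J)$ be the modular polynomial on the diagonal. If $m'=1$, let $\Phi(J)=J(J-1728)$. In both cases $\Phi$ has degree $O(m^2)$, its roots are algebraic integers, and its leading coefficient divides $m$. Moreover $\Phi(j\circ\pi_1)/f$ is analytic on $\mathbb B$ and bounded by $e^{C\tau_v}$. For $m'>1$ this is because $f$ divides $j\circ\pi_2-j\circ\pi_1$, which divides $\Phi(j\circ\pi_1)$. For $m'=1$ it is because $f$ is the difference between $\lambda$ and one of its five other conjugates over the $j$-line.

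For integral $b$, the supremum of $|j\circ\pi_1-b|$ on $\mathbb B'$ is at least $e^{-C\tau_v}$. Therefore $f$ has $O(m^2)$ zeros $t_i$ in $\mathbb B'$, and its supremum there is at least $e^{-Cm^2\tau_v}$. Weierstrass preparation gives
$$-\log|f(0)|\le Cm^2\tau_v-\sum_i\log|t_i|.$$
Applying \eqref{eq:disc} to each $t_i$ proves \eqref{eq:close}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{DegreeOne}]
Let $m$ be the least degree of a genuine isogeny in $g_0\cR$. If $m>Z$, apply Proposition \ref{Sums}(b). So assume $m\le Z$. By \eqref{eq:onesided} and Proposition \ref{Count}, it suffices to bound the absolute value of the sum of the non-genuine terms in \eqref{eq:push}.

If $y\ne x$, every term is non-genuine, and $y$ is represented by $\gamma z$ for some $\gamma\in\cR$ of determinant $m$. The bound then follows from \eqref{eq:Mumford} and Proposition \ref{Close}. If $y=x$, the sum is twice the difference between the self-pairings of $x$ on $X$ and of a lift of $x$ on $X(N)$. The depths $c_v$ do not increase on passing to the lift. By Propositions \ref{Self} and \ref{Cusps}, both self-pairings therefore differ from $2h_F(E)$ by $\preceq\cE$.
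\end{proof}

\section{Ruling out large stable subgroups}\label{sec:stable}
We now prove Theorem \ref{Stable}. Replacing $F$ by $F(E[2])$ and $V$ by $V+E[2]$ changes the quantities involved by bounded factors, so we do this. We may assume that $T=|V|$ is large. Write $H=H(E)$, $N=60T$ and $R=T/[F(V):F]$. Fix a small $\eta>0$ and put $Z=e^2T^\eta$. We may assume $Z\le T$, as otherwise there is nothing to prove.

Let $X_V/\Q$ be the modular curve classifying elliptic curves with an embedding of the abstract group $V$. It need not be geometrically connected. We define classes of points component by component, and points on different components have pairing zero. Let $x\in X_V(F(V))$ be the given point, and let $D=\sum_\sigma x^\sigma$, summed over the embeddings of $F(V)$. The class of $D$ is rational. The Hecke operators $T_k$ with $(k,N)=1$ are defined over $\Q$, so
\begin{equation}\label{eq:trace}
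\langle T_kD,D\rangle=[F(V):\Q]\,\langle T_kx,D\rangle.
\end{equation}

\begin{proposition}\label{RankZero}
Let $L=Z^2T^{1+\eta}$. Then
$$\langle x,D\rangle\preceq\sum_{\substack{Z<k\le N^9\\(k,N)=1}}\frac{e^{-k/L}}k\,|\langle T_kx,D\rangle|.$$
\end{proposition}

\begin{proof}
The $T_k$ are commuting normal operators on $\operatorname{Pic}^0(X_V)(\Q)\otimes\C$. Let $f=\sum a_kq^k$ be the newform attached to one of their systems of eigenvalues on this space. We need two facts about $f$.

First, $L(f,1)=0$. Indeed, by Eichler--Shimura and Faltings, the corresponding factor of $\operatorname{Pic}^0(X_V)$ is isogenous to a power of $A_f$. Kato's theorem \cite[Theorem 14.2 and Corollary 14.3]{Kat04} says that $A_f(\Q)$ is finite when $L(f,1)\ne0$.

Second, the conductor of $f$ divides $T=N_1N_2$. The level group of $X_V$ is conjugate to the group of matrices $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\GL_2(\hat\Z)$ with $T\mid c$, $a\equiv1\pmod{N_2}$ and $d\equiv1\pmod{N_1}$. So $f$ is the twist, by a character modulo $N_2$, of a form of level $T$ whose nebentypus is defined modulo $N_1$. By \cite[Proposition 3.64]{Shi71}, its conductor divides $\operatorname{lcm}(T,N_2^2,N_1N_2)=T$.

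Put $\beta_k=\sum_{a\mid k,\,a\le Z}\mu(a)$. Then $\beta_1=1$, and $\beta_k=0$ for $1<k\le Z$. We have
$$\sum_{(k,N)=1}\frac{\beta_ka_k}{k^s}=L(f,s)\prod_{p\mid N}L_p(f,s)^{-1}\sum_{\substack{a\le Z\\(a,N)=1}}\mu(a)\prod_{p\mid a}\big(1-L_p(f,s)^{-1}\big).$$
The right side is entire and vanishes at $s=1$. On the line $\operatorname{Re}s=\frac12$, which is the left edge of the critical strip, the convexity bound shows that its absolute value is $\preceq ZT^{1/2}|s|^2$. Mellin inversion and a shift of contour give
$$\Big|\sum_{(k,N)=1}\frac{\beta_ka_k}ke^{-k/L}\Big|\preceq Z(T/L)^{1/2}=T^{-\eta/2}.$$
The terms with $k>N^9$ are negligible, since $L\le T^4$. So for large $T$ the operator $\sum\beta_kk^{-1}e^{-k/L}T_k$, summed over $k\le N^9$ prime to $N$, has norm at most $\frac12$. Apply it to $D$, pair with $D$, and use \eqref{eq:trace} and $|\beta_k|\preceq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Stable}]
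Let $\cR$ be the ring of endomorphisms of $E[N]$ that act on $V$ by an element of $\cO$. It has index $T^2/|\cO|\ge T/B$ and satisfies the hypotheses of Section \ref{sec:isog}.

For an embedding $\iota\colon F\to\Qb$, let $\Psi_\iota\subset\Hom(E[N],E^\iota[N])$ be the set of maps that agree on $V$ with some $\sigma\in\Gal(\Qb/\Q)$ extending $\iota$. The projection formula from $X(N)$ to the components of $X_V$ gives
\begin{equation}\label{eq:expand}
\langle T_kx,D\rangle=\sum_\iota\ \sum_{\gamma\in\Psi_\iota,\ \deg\gamma=k}\langle\gamma\rangle.
\end{equation}
We use two descriptions of $\Psi_\iota$. It is contained in the subgroup $\sigma\cR$, for any one $\sigma$ extending $\iota$. It is also a union of $T/R$ cosets of $\fA$, each consisting of maps injective on $V$.

We first bound $\langle x,D\rangle$ above. Split the sum in Proposition \ref{RankZero} into dyadic ranges $k\asymp Y$. For $Z\le Y\le T/(ZB^2)$, the first description and Proposition \ref{Sums}(a) give
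$$W(\Psi_\iota,Y)/Y\preceq HZ^{-1/2}.$$
For $Y>T/(ZB^2)$, the second description and Proposition \ref{Sums}(c) give
$$W(\Psi_\iota,Y)/Y\preceq H\,(ZB^2+Y/T)/R.$$
Summing over $Y$ with the exponential weight, and over the $e$ embeddings, we obtain
\begin{equation}\label{eq:upper}
\langle x,D\rangle\preceq eH\big(Z^{-1/2}+Z^2B^2T^\eta/R\big).
\end{equation}

For a lower bound take $k=1$ in \eqref{eq:expand}. The genuine terms are nonnegative. One of them is the identity of $E$, and it differs from $2h_F(E)$ by $\preceq\cE$, by Propositions \ref{Self} and \ref{Cusps}. If $\Psi_\iota$ contains a symplectic $g_0$, then $\Psi_\iota\subset g_0\cR$. So Proposition \ref{DegreeOne} bounds the non-genuine terms, and
$$H\preceq\langle x,D\rangle+e\big(Z^{-1/2}H+Z^7\cE\big).$$
Combining this with \eqref{eq:upper} gives
$$H\preceq eH\big(Z^{-1/2}+Z^2B^2T^\eta/R+Z^7BT^{-1/6}\big)+eZ^7.$$

Since $eZ^{-1/2}=T^{-\eta/2}$, the first term can be absorbed on the left. Thus, up to a factor $T^{O(\eta)}$, one of the inequalities
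$$R\le e^5B^2,\qquad T\le e^{90}B^6,\qquad H\le e^{15}$$
holds. In the first two cases we are done, since $R\le T$. In the third we use David's bound \cite[Th\'eor\`eme 1.2]{Dav97}: over a field of degree $d'$, the torsion subgroup of $E$ has order $O(d'(H+\log d'))$ with an absolute constant. Over $F(V)$ it gives $R\ll e(H+\log T)$, which is again enough. As $\eta$ is arbitrary, the theorem follows.
\end{proof}

\section{Reducing to stable subgroups}\label{sec:groups}
It remains to deduce Theorem \ref{Main}. The CM case is \cite[Theorem 1]{CP15}, so assume that $E$ has no CM. Let $T=|E(K)_{\tors}|$. Replace $E$ by a model over $F=\Q(j(E))$. The original torsion group becomes a subgroup $V_0$ of order $T$ with $[F(V_0):F]\le2d$, and this inequality persists when we enlarge $F$.

For $p\mid T$ let $G_p\subset\GL_2(\Z_p)$ be the image of $\Gal(\Qb/F)$. We first adjoin $E[12]$ to $F$. We then arrange that for each $p\mid T$ with $p\ge5$, the reduction of $G_p$ modulo $p$ has one of the following types:
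\begin{enumerate}[(i)]
\item it contains $\SL_2(\mathbb F_p)$;
\item it is nonabelian, lies in a Borel subgroup, and has an element whose ratio of eigenvalues is not $\pm1$;
\item its projective image is cyclic of order greater than $2$;
\item it is scalar.
\end{enumerate}
By Dickson's classification, any other subgroup has a subgroup of index at most $60$ of type (iii) or (iv). Passing to it may disturb other primes. But a subgroup of a group of type (iii) is of type (iii) or has a scalar subgroup of index at most two, so each prime needs at most two such steps. In the end
\begin{equation}\label{eq:degree}
e=[F:\Q]\le C^{1+\omega(T)}d_0\ll_\eps T^\eps d_0.
\end{equation}

The closed commutator subgroup $G_p'$ equals $\SL_2(\Z_p)$ in type (i), and is a pro-$p$ group in all other cases. For different $p$ these groups have no common simple quotient. By Goursat's lemma, the image of Galois in $\prod_{p\mid T}G_p$ therefore contains $\prod_{p\mid T}G_p'$.

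If Galois acts on $E[M]$ by scalars, then $[F(E[M]):F]\le M$, and Theorem \ref{Stable} with $B=1$ gives $M\ll_\eps e^{90+\eps}$. So if $a_p$ is the largest integer for which $G_p$ is scalar modulo $p^{a_p}$, then
\begin{equation}\label{eq:scalar}
M_0:=\prod_{p\mid T}p^{a_p}\ll_\eps e^{90+\eps}.
\end{equation}

For a subgroup $U\subset E[T]$ put $R(U)=|U|/[F(U):F]$. We have
$$R(U_1+U_2)\,R(U_1\cap U_2)\ge R(U_1)\,R(U_2).$$
So the subgroups maximizing $R$ are closed under intersection. Let $V$ be the smallest one. It is Galois stable, and $[F(V):F(U)]<[V:U]$ for every proper subgroup $U\subset V$. Let $V_p$ be its $p$-part, and let $\Delta_p$ be the image of $G_p'$ in $\operatorname{Aut}(V_p)$. Since $G_p'$ can act on $V_p$ alone, we obtain
\begin{equation}\label{eq:extremal}
\#\{\sigma\in\Delta_p:\sigma\text{ is the identity on }U\}<[V_p:U]\qquad\text{for all }U\subsetneq V_p.
\end{equation}

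\begin{proposition}\label{Ring}
The ring $\cO\subset\End(V)$ generated by Galois satisfies $|\cO|\le4M_0^4|V|$.
\end{proposition}

\begin{proof}
Fix $p\mid T$ with $V_p\ne0$, and write $a=a_p$. Type (i) cannot occur, since then $V_p=E[p^k]$ and $|\Delta_p|>|V_p|$, contrary to \eqref{eq:extremal}. So $G_p'$ is a pro-$p$ group. Write $V_p=\Lambda'/\Lambda$, where $\Lambda$ is the Tate module.

We first show that $\Delta_p$ is cyclic. For $\sigma\in G_p'$ we have
\begin{equation}\label{eq:power}
\sigma^p-1=pu(\sigma-1)\qquad\text{with }u\in\GL(\Lambda).
\end{equation}
For $p\ge5$ this follows from $(\sigma-1)^2\equiv0\pmod p$, and for $p\le3$ from $\sigma\equiv1\pmod{p^2}$. So the elements of $\Delta_p$ of order dividing $p^k$ are exactly those fixing $p^kV_p$. Applying \eqref{eq:extremal} to $U=pV_p$, we see that $\Delta_p$ has at most one subgroup of order $p$. Hence it is cyclic or generalized quaternion. When $p=2$, an element $\sigma$ of order dividing $4$ satisfies $(\sigma-1)V_2\subset E[4]$, on which Galois acts trivially. Such elements commute, which excludes the quaternion case.

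Choose $g\in G_p$ that is not scalar modulo $p^{a+1}$. In types (ii) and (iii) choose it with trace a unit, and in type (ii) with distinct eigenvalues modulo $p$. Then $\theta=\operatorname{tr}g/\det g$ is a unit for odd $p$, and twice a unit for $p=2$. Put $r_0=a$ for odd $p$ and $r_0=a+1$ for $p=2$. We claim that
\begin{equation}\label{eq:commute}
p^{r_0}(gh-hg)V_p=0\qquad\text{for all }h\in G_p.
\end{equation}

Let $\sigma=ghg^{-1}h^{-1}$ have order $p^r$ on $V_p$. By \eqref{eq:power}, the claim says that $r\le r_0$, and we may assume $r\ge1$. The map $p^r(\sigma-1)\colon\Lambda'\to\Lambda$ is nonzero modulo $p$. If it had rank one modulo $p$, then $\sigma^{p^{r-1}}$ would fix a subgroup of index $p$ in $V_p$, contrary to \eqref{eq:extremal}. Hence $(\sigma-1)\Lambda'=p^{-r}\Lambda$.

Now let $\sigma_2=g^2hg^{-2}h^{-1}$. The Cayley--Hamilton theorem for $g^{-1}$ and $hg^{-1}h^{-1}$ gives
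$$\sigma_2-1=\theta g(\sigma-1).$$
So $\sigma_2$ has order at most $p^r$ in the cyclic group $\Delta_p$, and it agrees on $V_p$ with some $\sigma^k$, $k\ge1$. Cancelling $\sigma-1$ on the right, we get
$$\theta g\equiv1+\sigma+\dots+\sigma^{k-1}\pmod{p^r\End(\Lambda)}.$$
If $a\ge1$, then $\sigma\equiv1\pmod{p^{2a}}$, while $\theta g$ is not scalar modulo $p^{r_0+1}$. Since $r_0+1\le2a$, this forces $r\le r_0$. If $a=0$, the right side is scalar modulo $p$ in type (iii), and has a single eigenvalue modulo $p$ in type (ii). Both contradict the choice of $g$, so in fact $r=0$. This proves \eqref{eq:commute}.

By linearity, \eqref{eq:commute} holds for all $h$ in the $p$-part $\cO_p$ of $\cO$. Write $g=b+p^ag_1$, with $b\in\Z_p$ and $g_1$ non-scalar modulo $p$. Choose a linear form $\phi$ on $\Lambda$ such that $\phi$ and $\phi g_1$ are a basis of its dual. Consider the additive map
$$\cO_p\to\Hom(V_p,\Q_p/\Z_p),\qquad h\mapsto\phi h.$$
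An element $h$ of the kernel is determined by $\phi g_1h$, which is killed by $p^{r_0+a}$ because of \eqref{eq:commute}. So the kernel has order at most $p^{2(r_0+a)}$, and $|\cO_p|\le p^{2(r_0+a)}|V_p|$. Multiplying over $p$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Apply Theorem \ref{Stable} to $V$ with $B=4M_0^4$. Since $|V|\le T^2$, the bounds \eqref{eq:degree} and \eqref{eq:scalar} give, after renaming $\eps$,
$$\frac T{2d}\le R(V_0)\le R(V)\ll_\eps T^\eps e^{90}M_0^{24}\ll_\eps T^{2\eps}d_0^{2250+\eps}.$$
As $d_0\le d$ and $\eps$ is arbitrary, we conclude that $T\ll_\eps d_0^{2250}d^{1+\eps}$. Every constant in the argument is effective.
\end{proof}

\end{document}
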